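\documentclass[12pt]{amsart}

\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand\bbz{\mathbb{Z}}
\newcommand\bbr{\mathbb{R}}
\newcommand\bbc{\mathbb{C}}
\newcommand\bbh{\mathbb{H}}
\newcommand\cM{\mathcal{M}}
\newcommand\cC{\mathcal{C}}
\newcommand\hG{\widehat{\Gamma}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\rk{\operatorname{rk}}
\newcommand\sgn{\operatorname{sgn}}

\begin{document}
\baselineskip=16pt

\title[Parabolic bundles of large rank]{Parabolic bundles of large rank and the Hilbert--Schmidt stability of Fuchsian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove that every finitely generated discrete group of isometries of the hyperbolic plane is Hilbert--Schmidt stable. That is, unitary matrices which nearly satisfy its relations are close to a representation of the same dimension, uniformly in the dimension. This includes the triangle groups and the reflection groups. Geometrically, it says that a point of an extended moduli space with small moment map is close to a moduli space of parabolic bundles, however large the rank. The proof replaces the gauge transformation of the Hitchin--Kobayashi correspondence by its graph in a Grassmannian.
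\end{abstract}

\maketitle

\section{Introduction}

The theorems of Narasimhan--Seshadri \cite{NS} and Mehta--Seshadri \cite{MS} turn the equation
\begin{equation}\label{rel}
\Bigl(\prod_{j=1}^g[A_j,B_j]\Bigr)\,C_1\cdots C_\ell\,=\,1
\end{equation}
in $n\times n$ unitary matrices, with prescribed conjugacy classes for the $C_i$, into a problem on semistable parabolic bundles. For $g=0$ it is the multiplicative Horn problem. The moduli spaces of solutions sit inside universal spaces, namely the extended moduli spaces of Jeffrey \cite{Je} and their Grassmannian compactifications, built by Bhosle, Biswas and Hurtubise \cite{BBH}. One adds a puncture, lets the right hand side of \eqref{rel} be $\exp(2\pi\sqrt{-1}\delta)$, and recovers the solutions as the zero level of the moment map $\delta$.

For fixed $n$, compactness shows that a point with small moment map lies near the zero level. This paper asks whether the same holds uniformly in $n$, when the $C_i$ have fixed finite orders. In the operator norm it does not, by an example of Kazhdan \cite{Ka}. We use the normalized Hilbert--Schmidt norm $\|a\|_2=(\frac1n\Tr a^*a)^{1/2}$.

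A finitely presented group $\Gamma=\langle S\mid R\rangle$ is \emph{Hilbert--Schmidt stable} if for every $\epsilon>0$ there is an $\epsilon'>0$ with the following property. For every $n$, every map $S\to U(n)$ which satisfies $\|r-1\|_2<\epsilon'$ for all $r\in R$ is within $\epsilon$ of a homomorphism $\Gamma\to U(n)$.

\begin{thm}\label{main}
Every finitely generated discrete group of isometries of the hyperbolic plane is Hilbert--Schmidt stable.
\end{thm}

For instance, fix $m_1,m_2,m_3$ with $\sum 1/m_i<1$. If $C_i^{m_i}=1$ and $\|C_1C_2C_3-1\|_2$ is small, then the $C_i$ are close to unitary matrices of the same size which satisfy all four relations exactly. The multiplicities of the eigenvalues may have to change slightly; see Section \ref{sec7}. The proof does not give an explicit $\epsilon'$.

Hadwin and Shulman \cite{HS} proved stability for virtually abelian groups and for one-relator groups with nontrivial center. Gerasimova and Shchepin \cite{GS} proved it for virtually free groups, which is the case of Theorem \ref{main} where the quotient is not compact. For closed surface groups, Lazarovich, Levit and Minsky \cite{LLM} proved an analogue for permutations, in which the dimension is allowed to grow. In the other direction, infinite residually finite groups with property (T) are not stable \cite{BL}, and neither is $F_2\times F_2$ \cite{Io}.

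Theorem \ref{main} includes the closed surface groups, but it is aimed at genus zero. There the group may admit no splitting as an amalgam, so one cannot cut along a curve. The equation \eqref{rel} is also solvable only for some multiplicities, and it has rigid solutions. Our argument treats all signatures alike. We will show:

\begin{itemize}
\item that the multiplicities of an almost representation are within $o(n)$ of those of a true one. This comes from a saturation property of bundles, modelled on the work of Schofield \cite{Sc}, Derksen--Weyman \cite{DW} and Belkale \cite{Be};
\item that the Hitchin--Kobayashi correspondence then corrects any almost representation which is irreducible in a quantitative sense;
\item that a reducible almost representation can be made irreducible by a deformation of size $t$ which violates the relations only by $o(t^2)$. The deformation is of the second order kind studied by Goldman \cite{Go}, and its direction is a random matrix. We control that matrix by counting almost commuting matrices, a method which goes back to von Neumann \cite{vN}; see also \cite{Ha}.
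\end{itemize}

The second step is where the Grassmannian enters. We have no bound, uniform in $n$, on the complex gauge transformation $g$ which makes a connection flat. We borrow from \cite{BBH} the device of replacing an isomorphism by its graph. The graph of $g$ is a holomorphic subbundle of degree zero in an almost flat bundle, so it is almost parallel. Hence the moment map $(1-g^*g)(1+g^*g)^{-1}$ of the Grassmannian is almost parallel too, and irreducibility forces it to be nearly scalar.

Section \ref{sec2} fixes the notation. Section \ref{sec3} chooses the multiplicities, and Section \ref{sec4} proves the estimate for the correspondence. Section \ref{sec5} constructs the deformation. The theorem is proved in Section \ref{sec6}, and Section \ref{sec7} contains examples.

\section{Extended moduli spaces and almost representations}\label{sec2}

\subsection{Definitions and notation}
We write $\tau$ for the normalized trace, $\|a\|_1=\tau(|a|)$, and $\|a\|$ for the operator norm. The letter $C$ denotes constants which do not depend on the rank.

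By \cite{GS} we may assume that the group $\Gamma$ acts cocompactly on the hyperbolic plane $\bbh$. Let $\sgn:\Gamma\to\{\pm1\}$ be the orientation character and $\Gamma^+$ its kernel. Fix a torsion free subgroup $\Gamma_0\subset\Gamma^+$ which is normal and of finite index $h$ in $\Gamma$. Put $\Sigma=\bbh/\Gamma_0$.

A \emph{$\Gamma$-bundle} is a Hermitian vector bundle on $\Sigma$ with a unitary action of $\Gamma/\Gamma_0$, and similarly for $\Gamma^+$. Connections on such bundles, and holomorphic structures on $\Gamma^+$-bundles, are always taken to be invariant. Degrees are computed on $\Sigma$. Flat $\Gamma$-bundles correspond to unitary representations of $\Gamma$. Holomorphic $\Gamma^+$-bundles correspond to parabolic bundles with rational weights on $\bbh/\Gamma^+$.

Let $Z_1,\dots,Z_\ell$ represent the conjugacy classes of maximal nontrivial finite subgroups of $\Gamma^+$. Each is cyclic and fixes one point. The \emph{type} of a $\Gamma^+$-bundle is the list of characters of the $Z_i$ on the fibers at these points, divided by the rank. Types are rational points of the affine space $\mathcal T$ of $\ell$-tuples of real combinations of irreducible characters with value $1$ at the identity. Let $\mathrm{reg}\in\mathcal T$ be the point given by the regular characters. Smooth $\Gamma^+$-bundles are classified by rank, degree and type \cite{FS}.

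Let $S$ be a holomorphic subbundle of a Hermitian holomorphic bundle with curvature $F$, and let $\Pi$ be the orthogonal projection onto $S$. We will use the Chern--Weil formula
\begin{equation}\label{CW}
2\pi\deg S\,=\,\int_\Sigma\Tr\bigl(\sqrt{-1}\,\Pi\,{*F}\bigr)-\frac12\int_\Sigma\Tr|\nabla\Pi|^2 .
\end{equation}

\subsection{The punctured orbifold}
Choose $o\in\bbh$ with trivial stabilizer, and let $P$ be its Dirichlet polygon. The group $\Gamma$ permutes the tiles $\gamma P$ simply transitively. Their boundaries form a graph $Y$, which we subdivide so that no element of $\Gamma$ reverses an edge. The punctured plane $\bbh\setminus\Gamma o$ retracts equivariantly onto $Y$.

Let $T$ be the universal cover of $Y$, and let $\hG$ be the group of all lifts to $T$ of elements of $\Gamma$. It acts on the tree $T$ with finite stabilizers and finite quotient, so it is the fundamental group of a finite graph of finite groups. Fix a vertex $v_0\in T$ over a vertex of $P$. Lift $\partial P$ to a path $e_1,\dots,e_N$ from $v_0$ to $wv_0$, where $w$ is a deck transformation. Then
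\[
\Gamma\,=\,\hG/\langle\!\langle w\rangle\!\rangle .
\]
We write $\hG^+$ for the inverse image of $\Gamma^+$. If $\Gamma=\Gamma^+$, then $\hG$ is the free product of the $Z_i$ and a free group, and $w$ is the word on the left of \eqref{rel}.

A representation $\sigma:\hG\to U(n)$ gives a flat equivariant bundle on $\bbh\setminus\Gamma o$. The type of this bundle depends only on the restrictions of $\sigma$ to the vertex stabilizers. We call it the type of $\sigma$.

\begin{lem}\label{conn}
There is a $\Gamma$-bundle $E$ with a unitary connection $A$, equal to the flat bundle of $\sigma$ outside fixed small discs about the punctures, such that
\[
\int_\Sigma\|{*F_A}\|_1\,\le\, C\,\|\sigma(w)-1\|_1 .
\]
If $\Gamma\ne\Gamma^+$, or if $\det\sigma(w)=1$, we can take $\deg E=0$.
\end{lem}

\begin{proof}
Write $\sigma(w)=\exp(2\pi\sqrt{-1}\delta)$, with the eigenvalues of $\delta$ in $(-1/2,1/2]$. Then $\|\delta\|_1\le\|\sigma(w)-1\|_1$. Near $o$ the flat connection has the form $d\pm\sqrt{-1}\,\delta\,d\theta$. Multiply the second term by a radial cutoff function vanishing near $o$, and transport the result by $\Gamma$. This gives the estimate.

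If $\Gamma\neq\Gamma^+$, an orientation reversing map of $\Sigma$ lifts to $E$, so $\deg E=0$. Otherwise $\deg E=\pm h\Tr\delta$. If $\det\sigma(w)=1$, then $\Tr\delta$ is an integer, and we subtract it from one eigenvalue of $\delta$. This at most doubles $\|\delta\|_1$.
\end{proof}

\begin{dfn}
A representation $\sigma:\hG\to U(n)$ is \emph{admissible} if some representation $\Gamma^+\to U(n)$ has the same type.
\end{dfn}

Direct sums of admissible representations are admissible. If $\Gamma=\Gamma^+$, then $\det\sigma(w)$ is determined by the rank and type, so it equals $1$ for admissible $\sigma$. In all cases, then, an admissible $\sigma$ gives a bundle $E$ of degree zero which is smoothly isomorphic to a flat $\Gamma^+$-bundle.

\subsection{Ultraproducts}
Fix a nonprincipal ultrafilter on the natural numbers. Limits in the index $\nu$, and the words ``almost all $\nu$'', refer to it. Given dimensions $n=n_\nu$, let $\cM$ be the algebra of norm bounded sequences $a_\nu\in M_n(\bbc)$, modulo those with $\|a_\nu\|_2\to0$.

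Call a homomorphism $\rho:\Gamma\to U(\cM)$ \emph{liftable} if it is represented by a sequence of homomorphisms $\Gamma\to U(n_\nu)$. A sequence of counterexamples to stability would define a homomorphism which is not liftable. So it suffices to prove that every $\rho$ is liftable. This is trivial if $n_\nu$ stays bounded, and we assume that $n_\nu\to\infty$.

We recall some standard facts. The algebra $\cM$ is a $\mathrm{II}_1$ factor. Unitaries, and finite families of orthogonal projections, lift to matrices. A nonzero corner $e\cM e$ is again such an ultraproduct. Two unitary representations of a finite group in $\cM$ with the same trace are conjugate, and so are two unital copies of $M_d(\bbc)$.

The space $L^2(\cM)$ is a closed subspace of the ultraproduct $\mathcal H$ of the Hilbert spaces $(M_n(\bbc),\|\cdot\|_2)$. Norm bounded sequences act on $L^2(\cM)$ through their classes in $\cM$. For $a\in\mathcal H$ we write $a_\nu\to a$ if the sequence $(a_\nu)$ represents $a$.

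Suppose that for each $k$ a condition holds for almost all $\nu$. Then it holds for almost all $\nu$ with $k=k(\nu)$, for some $k(\nu)\to\infty$. We call this \emph{letting $k$ grow slowly}. It shows that a pointwise $\|\cdot\|_2$-limit of liftable homomorphisms is liftable.

\section{The choice of weights}\label{sec3}

\subsection{Saturation}
For a holomorphic $\Gamma^+$-bundle $E$, let $E^+$ be the step of the Harder--Narasimhan filtration which contains exactly the factors of positive slope. It is invariant. Its degree $\deg^+E$ is the largest degree of a subsheaf of $E$, the zero sheaf included. A bundle of degree zero is semistable exactly when $\deg^+E=0$.

In a holomorphic family of bundles on $\Sigma$, each locus $\{\deg^+\ge d\}$ is a closed analytic subset of the base. This follows from the properness of relative Quot spaces, as in \cite{Sh}.

For a smooth $\Gamma^+$-bundle $E$, let $d(E)$ be the minimum of $\deg^+$ over its holomorphic structures.

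\begin{lem}\label{sat}
We have $d(E^{\oplus k})\ge k\,d(E)$ for all $k\ge1$.
\end{lem}

\begin{proof}
Put $d=d(E)$. Choose a holomorphic structure with $\deg^+E=d$ and, subject to this, with $S=E^+$ of maximal rank. Put $Q=E/S$. We claim that every equivariant extension
\[
0\longrightarrow Q\longrightarrow E'\longrightarrow S\longrightarrow0
\]
splits. The bundle $E'$ is smoothly isomorphic to $E$, so $S'=(E')^+$ has degree at least $d$. On the other hand $\deg(S'\cap Q)\le0$, and the image of $S'$ in $S$ has degree at most $d$. So $S'$ and its image both have degree $d$. Every nonzero quotient of $S$ has positive degree, so the image is $S$. By maximality $\rk S'\le\rk S$. Hence $S'\to S$ is an isomorphism, which proves the claim.

It follows that the invariant part of $H^1(\Sigma,\mathrm{Hom}(S^{\oplus k},Q^{\oplus k}))$ vanishes. So the subbundle $S^{\oplus k}$ deforms along with any small deformation of $E^{\oplus k}$. Join the $\bar\partial$-operator of $E^{\oplus k}$ to any other invariant one by a complex line. On this line the analytic set $\{\deg^+\ge kd\}$ has an interior point, so it is the whole line.
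\end{proof}

\begin{lem}\label{interior}
There is an open neighborhood $\mathcal V$ of $\mathrm{reg}$ in $\mathcal T$ whose rational points are all types of flat $\Gamma^+$-bundles.
\end{lem}

\begin{proof}
The nontrivial elements of $Z_1,\dots,Z_\ell$ are pairwise nonconjugate in $\Gamma^+$. Fuchsian groups are conjugacy separable \cite{FR}, so these elements stay nontrivial and pairwise nonconjugate in some finite quotient. Restriction therefore maps the affine span of the normalized characters of this quotient onto $\mathcal T$. The map is defined over the rationals, and the regular character is an interior point of the simplex of normalized characters. Take for $\mathcal V$ the image of the open simplex.
\end{proof}

\begin{prop}\label{weights}
Let $E_\nu$ be holomorphic $\Gamma^+$-bundles of ranks $n_\nu\to\infty$, whose types tend to $\alpha$. Suppose that $\deg E_\nu$ and $\deg^+E_\nu$ are $o(n_\nu)$. Let $\eta\in(0,1)$ be rational. Then every smooth $\Gamma^+$-bundle $E$ of degree zero, with type in $(1-\eta)\alpha+\eta\mathcal V$, carries a flat unitary connection.
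\end{prop}

\begin{proof}
Adding the summand $(\det E_\nu)^{-1}$, we may assume that $\deg E_\nu=0$. Let $\alpha_\nu$ be the type of $E_\nu$. For almost all $\nu$ the type of $E$ is $(1-\eta)\alpha_\nu+\eta\beta_\nu$, where $\beta_\nu$ is a rational point of $\mathcal V$. So there are positive integers $k,k'$, a flat bundle $W$, and a smooth isomorphism
\[
E^{\oplus k}\,\cong\, E_\nu^{\oplus k'}\oplus W .
\]
By Lemma \ref{sat},
\[
d(E)\,\le\,\frac{k'}{k}\deg^+E_\nu\,\le\,\rk E\cdot\frac{\deg^+E_\nu}{\rk E_\nu}.
\]
The right hand side tends to zero. So $E$ has a semistable holomorphic structure, and hence a flat unitary connection \cite{MS}.
\end{proof}

\subsection{Admissible lifts}

\begin{prop}\label{adm}
Every homomorphism $\rho:\Gamma\to U(\cM)$, pulled back to $\hG$, is represented by a sequence of admissible representations $\sigma_\nu:\hG\to U(n_\nu)$.
\end{prop}

\begin{proof}
Consider the graph of groups of $\hG$. Let $L$ be the lattice of families of virtual characters of the vertex groups which agree on the edge groups. The trace of $\rho$ defines $\chi_\infty\in L\otimes\bbr$, with nonnegative coordinates. The normalized regular characters define $\chi_{\rm reg}\in L\otimes\bbr$, with positive coordinates.

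To give a representation of $\hG$, it is enough to give representations of the vertex groups and, for each edge, a unitary intertwiner of the two restrictions to the edge group. So every family of true characters in $L$ comes from a representation.

We first claim that if $\chi_\nu\in L$ are families of true characters of dimension $n_\nu$, and $\chi_\nu/n_\nu\to\chi_\infty$, then $\rho$ is represented by representations of $\hG$ with these characters (compare \cite{GS}). Choose representations of the vertex groups with characters $\chi_\nu$, and conjugate them so that they represent the restrictions of $\rho$. For each edge, lift the intertwiner given by $\rho$ and average it over the edge group. We get exact intertwiners $a_\nu$ with $\||a_\nu|-1\|_2\to0$. The two restrictions to the edge group are isomorphic, so the polar part of $a_\nu$ extends to a unitary intertwiner. This represents the same element of $\cM$, and the claim follows.

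For rational $\eta\in(0,1)$, choose $\chi_\nu(\eta)\in hL+\bbz\cdot1$ of dimension $n_\nu$, at bounded distance from
\[
n_\nu\bigl((1-\eta)\chi_\infty+\eta\chi_{\rm reg}\bigr).
\]
For almost all $\nu$ it consists of true characters. Let $1/\eta$ grow slowly. The claim gives representations of $\hG$ which represent $\rho$, and Lemma \ref{conn} gives bundles $E_\nu$. Since $\rho(w)=1$, formula \eqref{CW} shows that they satisfy the hypotheses of Proposition \ref{weights}, where $\alpha$ is determined by $\chi_\infty$.

Now fix $\eta$, and let $\sigma$ have characters $\chi_\nu(\eta)$. If $\Gamma=\Gamma^+$, then $\det\sigma(w)=1$, because the multiplicities of the nontrivial characters of the $Z_i$ are divisible by $h$. So in all cases Lemma \ref{conn} attaches to $\sigma$ a bundle of degree zero. For almost all $\nu$ its type lies in $(1-\eta)\alpha+\eta\mathcal V$, and then $\sigma$ is admissible by Proposition \ref{weights}. Let $1/\eta$ grow slowly again, and apply the claim once more.
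\end{proof}

\section{The correspondence in large rank}\label{sec4}

We use the Hitchin--Kobayashi correspondence in the following form, due to Donaldson \cite{Do}, Daskalopoulos \cite{Da} and R\aa de \cite{Ra}. Let $A_0$ be a smooth unitary connection on a bundle over $\Sigma$. The Yang--Mills flow starting at $A_0$ has a unique solution $A_t$, defined for all $t\ge0$. It has the form $A_t=g_t\cdot A_0$, where
\begin{equation}\label{flow}
\dot g_t\,g_t^{-1}\,=\,-\sqrt{-1}\,{*F_{A_t}},\qquad g_0=1 .
\end{equation}
Thus $g_t$ is a holomorphic isomorphism from $A_0$ to $A_t$. If $A_0$ defines a semistable bundle of degree zero, then $A_t$ converges in the Sobolev space $L^2_1$ to a flat connection.

Fix a finite generating set of $\hG$.

\begin{prop}\label{graph}
Let $\sigma:\hG\to U(n)$ be admissible. There are a representation $\sigma':\Gamma\to U(n)$ and matrices $x$ and $y=y^*$, of operator norm at most $1$, such that
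\[
\|\sigma'(\gamma)x-x\sigma(\gamma)\|_2,\qquad
\|\sigma(\gamma)y-\sgn(\gamma)\,y\sigma(\gamma)\|_2,
\]
\[
\|x^*x+y^2-1\|_2,\qquad |\tau(y)|
\]
are all at most $C\,\|\sigma(w)-1\|_1^{1/2}$, for every generator $\gamma$.
\end{prop}

\begin{proof}
Put $\kappa=\|\sigma(w)-1\|_1$. We may assume that $\kappa>0$. Let $(E,A)$ be given by Lemma \ref{conn}, with $\deg E=0$.

We first approximate $A$ by semistable $\Gamma$-invariant connections. The $\Gamma^+$-invariant connections form a complex affine space, on which the complex structure is the Hodge star. By admissibility it contains a semistable point. An element of $\Gamma\setminus\Gamma^+$, if there is one, acts on this space as an antiholomorphic involution fixing $A$. So the semistable point can be written as $A+a+{*b}$, where $a$ and $b$ are $\Gamma$-invariant. In the holomorphic family $A+z_1a+z_2b$, the unstable points form a proper analytic subset of $\bbc^2$. Such a set is nowhere dense in $\bbr^2$. So there are semistable $\Gamma$-invariant connections $A_0$ arbitrarily close to $A$ in $C^\infty$.

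Run the flow from $A_0$. By uniqueness the $A_t$ are $\Gamma$-invariant. Their flat limit $A_\infty$ defines a representation $\sigma'$ of $\Gamma$. Fix a large $t$ and put $g=g_t$. By \eqref{flow}, $g$ is invariant under $\Gamma^+$. The other elements of $\Gamma$ change the sign of $*F$, so they take $g$ to $(g^*)^{-1}$.

The graph of $g$ is a holomorphic subbundle of degree zero in $(E,A_0)\oplus(E,A_t)$. The orthogonal projection onto it is
\[
\Pi\,=\,\begin{pmatrix}k&kg^*\\ gk&gkg^*\end{pmatrix},\qquad k=(1+g^*g)^{-1}.
\]
Put $\tilde x=2gk$ and $\tilde y=2k-1$. Then
\begin{equation}\label{circle}
\tilde x^*\tilde x+\tilde y^2\,=\,1 .
\end{equation}
Replacing $g$ by $(g^*)^{-1}$ fixes $\tilde x$ and changes the sign of $\tilde y$. So $\tilde x$ is $\Gamma$-invariant, and $\tilde y$ transforms by $\sgn$. Formula \eqref{CW}, divided by $n$, gives
\[
\int_\Sigma\|\nabla\tilde x\|_2^2+\|\nabla\tilde y\|_2^2\,\le\, C\int_\Sigma\|{*F_{A_0}}\|_1+\|{*F_{A_t}}\|_1 .
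\]
By \eqref{circle}, $\tilde x$ and $\tilde y$ have operator norm at most $1$. Hence, if $A_0$ is close enough to $A$ and $t$ is large enough, we have
\begin{equation}\label{parallel}
\int_\Sigma\|\nabla\tilde x\|_2^2+\|\nabla\tilde y\|_2^2\,\le\, C\kappa ,
\end{equation}
where the derivatives are now taken with respect to $A$ and $A_\infty$.

Remove from $\bbh$ the discs about $\Gamma o$, and pass to the universal cover. In parallel frames, $\tilde x$ and $\tilde y$ become matrix valued functions, and for $\gamma\in\hG$
\begin{equation}\label{equiv}
\begin{split}
\tilde x(\gamma z)&=\sigma'(\gamma)\,\tilde x(z)\,\sigma(\gamma)^{-1},\\
\tilde y(\gamma z)&=\sgn(\gamma)\,\sigma(\gamma)\,\tilde y(z)\,\sigma(\gamma)^{-1}.
\end{split}
\end{equation}
In this cover fix a bounded connected smooth domain $\Omega$ which contains a small disc and its translates by the generators. Let $x$ and $y$ be the means of $\tilde x$ and $\tilde y$ over $\Omega$. The constant in the Poincar\'e inequality for Hilbert space valued functions does not depend on the Hilbert space. So \eqref{parallel} gives
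\[
\int_\Omega\|\tilde x-x\|_2^2+\|\tilde y-y\|_2^2\,\le\, C\kappa .
\]
With \eqref{circle} and \eqref{equiv}, this proves the first three bounds.

If $\Gamma\neq\Gamma^+$, the bound on $\tau(y)$ follows from the second bound. If $\Gamma=\Gamma^+$, we may multiply $g$ by any positive constant without affecting the estimates. As the constant goes from $0$ to $\infty$, the number $\tau(y)$ goes continuously from $1$ to $-1$. We choose the constant so that $\tau(y)=0$.
\end{proof}

\begin{cor}\label{irred}
Suppose that the commutant of $\rho:\Gamma\to U(\cM)$ in $\cM$ consists of the scalars. If $\Gamma\ne\Gamma^+$, suppose also that all homomorphisms from $\Gamma^+$ to ultraproducts are liftable. Then $\rho$ is liftable.
\end{cor}

\begin{proof}
Apply Proposition \ref{graph} to the lifts given by Proposition \ref{adm}. In the limit we obtain a liftable $\rho'$, and elements $x,y\in\cM$, with
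\[
\rho'(\gamma)x=x\rho(\gamma),\quad \rho(\gamma)y=\sgn(\gamma)y\rho(\gamma),\quad x^*x+y^2=1,\quad\tau(y)=0 .
\]
Then $y^2$ is a scalar. If $y^2\ne1$, a multiple of $x$ is a unitary which conjugates $\rho$ to $\rho'$, and we are done. This is always the case when $\Gamma=\Gamma^+$, since then $y=0$.

Suppose that $y^2=1$, and put $e=(1+y)/2$. This projection commutes with $\rho(\Gamma^+)$, and any $\gamma_0\in\Gamma\setminus\Gamma^+$ exchanges it with $1-e$. Lift the representation $\rho e$ of $\Gamma^+$ in dimensions $\lfloor n_\nu/2\rfloor$. Induce to $\Gamma$, and add a trivial summand when $n_\nu$ is odd. We get a liftable $\rho''$ such that $\rho''e=\rho e$ on $\Gamma^+$ and $\rho''(\gamma_0)$ exchanges $e$ with $1-e$. The unitary $e+\rho(\gamma_0)e\rho''(\gamma_0)^{-1}$ conjugates $\rho''$ to $\rho$.
\end{proof}

\section{Deforming reducible representations}\label{sec5}

This section proves the following statement.

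\begin{prop}\label{red}
Let $\pi:\Gamma\to U(\cM)$ be a homomorphism such that the von Neumann algebra $\pi(\Gamma)''$ has no finite dimensional direct summand. Suppose that $\pi$ commutes with a projection $q$ such that
\[
0<\tau(q)<1/2,\qquad \tau(q\pi(\gamma))=0\quad\text{for all }\gamma\ne1 .
\]
Then $\pi$ is liftable.
\end{prop}

Put $p=1-q$, and let $\cC$ be the commutant of $\pi(\Gamma^+)$ in $\cM$. It contains $p$ and $q$, and it is normalized by $\pi(\Gamma)$. Fix admissible lifts $\sigma_\nu$ of $\pi$, and complementary projections $p_\nu,q_\nu$ which lift $p,q$.

A cocompact lattice has trivial centralizer in the isometry group of $\bbh$. So every $\gamma\ne1$ in $\Gamma$ has infinitely many $\Gamma^+$-conjugates. The vectors $q\pi(\gamma)$ are orthogonal and of equal length. For $s\in\cC$, the number $\tau(qsq\,\pi(\gamma))$ is constant on each $\Gamma^+$-conjugacy class. Bessel's inequality now gives
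\begin{equation}\label{icc}
\tau(qsq\,\pi(\gamma))=0\qquad(s\in\cC,\ \gamma\ne1).
\end{equation}

\subsection{Almost invariant matrices}
Let $C^0_\nu$ and $C^1_\nu$ be the spaces of $0$-cochains and $1$-cochains on $T$, with values in $M_n(\bbc)$, which are equivariant for $\hG^+$ acting by conjugation through $\sigma_\nu$. They are finite dimensional. We define inner products by summing over orbits and dividing by the orders of the stabilizers. For an edge $e$ from $e_-$ to $e_+$ we then have
\[
df(e)=f(e_+)-f(e_-),\qquad d^*Z(v)=\sum_{e_+=v}Z(e).
\]
Fix representatives of the orbits of edges.

For $\lambda>0$, let $V_\nu(\lambda)\subset C^0_\nu$ be the sum of the eigenspaces of $d^*d$ with eigenvalues at most $\lambda$. Let $W_\nu(\lambda)\subset M_n(\bbc)$ be spanned by the matrices $f(v_0)$ and $df(e)$, and their adjoints, where $f\in V_\nu(\lambda)$ and $e$ is a representative edge. Let $W(\lambda)\subset\mathcal H$ be the ultraproduct of these subspaces, and let $P_\lambda$ be the orthogonal projection onto it. Put
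\[
\theta(\lambda)=\lim_\nu\, n^{-2}\dim W_\nu(\lambda).
\]

\begin{lem}\label{low}
The following hold.
\begin{enumerate}
\item $\theta(\lambda)\to0$ as $\lambda\to0$.
\item $\cC\subset W(\lambda)$ for all $\lambda>0$.
\item Let $Z_\nu\in dC^0_\nu$ be a bounded sequence with $\|d^*Z_\nu\|\to0$. Then for each representative edge $e$, the sequence $Z_\nu(e)$ represents an element of $W(\lambda)$, for all $\lambda>0$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Delta=\sum(1-\gamma)^*(1-\gamma)$, summed over a finite generating set of $\hG^+$. It acts on $M_n(\bbc)$ by conjugation through $\sigma_\nu$. For $f\in V_\nu(\lambda)$ put $a=f(v_0)$. We have $\|df\|^2\le\lambda\|f\|^2$ and $\|f\|\le C\|a\|_2+C\|df\|$. So for small $\lambda$ the map $f\mapsto a$ is injective, and $\langle\Delta a,a\rangle\le C\lambda\|a\|_2^2$. Hence $\dim V_\nu(\lambda)$ is at most the number of eigenvalues of $\Delta$ in $[0,C\lambda]$.

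The normalized trace of $\gamma$ acting on $M_n(\bbc)$ is $|\tau(\sigma_\nu(\gamma))|^2$, which tends to $|\tau(\pi(\gamma))|^2$. Put $K=L^2(\pi(\Gamma)'')$. By convergence of moments, the eigenvalue distribution of $\Delta$ tends to its spectral measure at the vector $1\otimes1$ of $K\otimes\overline K$. An atom at $0$ would give a nonzero Hilbert--Schmidt operator on $K$ commuting with $\Gamma^+$. Then $K$ would have a finite dimensional subspace invariant under $\Gamma^+$, and so also one invariant under $\Gamma$. This would give a finite dimensional summand of $\pi(\Gamma)''$. So there is no atom, and (1) follows.

For (2), lift $s\in\cC$ to matrices, average them over the stabilizers of representative vertices, and extend equivariantly. We get $f_\nu\in C^0_\nu$ with $f_\nu(v)\to s$ for every $v$. Then $\|df_\nu\|\to0$, so the distance from $f_\nu$ to $V_\nu(\lambda)$ tends to zero.

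For (3), note that $dd^*\ge\lambda$ on the orthogonal complement of $dV_\nu(\lambda)$ in $dC^0_\nu$. So the distance from $Z_\nu$ to $dV_\nu(\lambda)$ tends to zero.
\end{proof}

\subsection{A generic off-diagonal matrix}
Let $\mathcal A$ be the set of products $s\pi(\gamma)$, with $s\in\cC$ and $\gamma\in\Gamma$. It is closed under products and adjoints.

\begin{lem}\label{gauss}
There is a $G\in p\cM q$ such that, for all $a,b,a',b'\in\mathcal A$ and all integers $j\ge1$,
\begin{align}
\langle aGb,a'Gb'\rangle&\,=\,\tau(p\,a'^*a)\,\tau(q\,bb'^*),\label{G1}\\
\|P_{1/j}(aGb)\|_2^2&\,\le\,\theta(1/j)\,\|a\|^2\|b\|^2 .\label{G2}
\end{align}
\end{lem}

\begin{proof}
Let $G_\nu=p_\nu G^0q_\nu$, where $G^0$ has independent complex Gaussian entries of variance $1/n$. For fixed matrices $a,b,a',b'$, the matrix versions of \eqref{G1} and \eqref{G2} hold in expectation. Also $\|G_\nu\|\le3$ with probability tending to one.

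Let $\Lambda$ be a linear map on $(M_n(\bbc),\|\cdot\|_2)$ of norm at most $2$, and fix $k\geq1$. By Gaussian concentration \cite{Le}, for large $n$ the number $\|\Lambda(G_\nu)\|_2$ is within $1/k$ of its root mean square, except with probability $\exp(-cn^2/k^2)$. Here $c>0$ is an absolute constant.

Consider the matrices of operator norm at most $1$ which are within $1/(4k)$ of $W_\nu(\lambda)$ in $\|\cdot\|_2$. Let $\mathcal N_\nu$ be a maximal $1/k$-separated set of them. Their projections to $W_\nu(\lambda)$ are $1/(2k)$-separated points of the unit ball, so
\[
|\mathcal N_\nu|\,\le\,(1+4k)^{2\dim W_\nu(\lambda)} .
\]
By Lemma \ref{low}(1), we can choose $\lambda$ so that $|\mathcal N_\nu|\le\exp(cn^2/(5k^2))$ for almost all $\nu$. By Lemma \ref{low}(2), every element of the unit ball of $\cC$ is within $1/k$ of an element represented by a sequence in $\mathcal N_\nu$.

Enumerate $\hG$ as $\gamma_1,\gamma_2,\dots$. Let $a,b,a',b'$ range over $\bigcup_{i\le k}\mathcal N_\nu\sigma_\nu(\gamma_i)$. Apply the concentration bound to the maps $G\mapsto aGb+\zeta a'Gb'$ with $\zeta^4=1$, and to the projections of $aGb$ onto $W_\nu(1/j)$ for $j\le k$. The total exceptional probability tends to zero. So for almost all $\nu$ we can choose $G_\nu$, of norm at most $3$, satisfying all these estimates for each of the integers $1,\dots,k$. Let $k$ grow slowly, and let $G$ be the class of $(G_\nu)$.

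On bounded sets, $aGb$ depends continuously on $a$ and $b$ for the norm $\|\cdot\|_2$. So \eqref{G2} follows, and \eqref{G1} follows by polarization.
\end{proof}

Put $G_\gamma=\pi(\gamma)G\pi(\gamma)^{-1}$. For $s,s'\in\cC$, formulas \eqref{G1} and \eqref{icc} give
\begin{equation}\label{orth}
\tau(G_{\gamma'}^*\,s\,G_\gamma\,s')\,=\,
\begin{cases}\tau(ps)\,\tau(qs')&\text{if }\gamma=\gamma',\\ 0&\text{otherwise.}\end{cases}
\end{equation}

\subsection{The deformation}
Since $\chi(\Sigma)<0$, the first $\ell^2$-Betti number of $\Gamma_0$ is positive \cite{CG}. So the tiling of $\bbh$ carries a nonzero real square summable $1$-cochain $\varphi$ which is closed and coclosed. For an oriented edge $e$ of $Y$ put
\[
c_e(\gamma)=\varphi(\gamma^{-1}e),\qquad X_e=\sum_{\gamma\in\Gamma}c_e(\gamma)\,G_\gamma,\qquad \xi_e=X_e-X_e^* .
\]
We have $c_e\in\ell^2(\Gamma)$, so by \eqref{orth} the sum converges in $L^2(\cM)$. The cochain $\xi$ is equivariant, skew-adjoint, closed and coclosed. We use the same letter for its pullback to $T$. By \eqref{orth},
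\begin{equation}\label{XX}
\tau(X_{e'}^*\,s\,X_e\,s')\,=\,\langle c_e,c_{e'}\rangle\,\tau(ps)\,\tau(qs')\qquad(s,s'\in\cC).
\end{equation}

Let $\sigma$ be a unitary representation of $\hG$. An \emph{edge function} for $\sigma$ assigns unitaries $u_e$ to the oriented edges of $T$, in such a way that
\[
u_{\bar e}=u_e^{-1},\qquad u_{\gamma e}=\sigma(\gamma)u_e\sigma(\gamma)^{-1}.
\]
Let $u(v,v')$ be the ordered product along the path from $v$ to $v'$. Then
\[
\sigma^u(\gamma)\,=\,u(v_0,\gamma v_0)\,\sigma(\gamma)
\]
is again a representation. On the stabilizer of a vertex $v$, it is the conjugate of $\sigma$ by $u(v_0,v)$. In particular it has the same type as $\sigma$.

\begin{lem}\label{deform}
There are positive numbers $t_\nu\to0$, and edge functions $u_\nu$ for $\sigma_\nu$, such that
\[
(u_{\nu,e}-1)/t_\nu\to\xi_e\ \text{ for every edge }e,\qquad
\|\sigma_\nu^{u_\nu}(w)-1\|_1=o(t_\nu^2).
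\]
\end{lem}

\begin{proof}
We work first in $\cM$. Let $\zeta$ be an equivariant $1$-cochain on $Y$ with skew-adjoint values in $\cM$. Orient the edges invariantly, and put $u_e=\exp(t\xi_e)\exp(t^2\zeta_e)$ on the positive ones. This defines an edge function for $\pi$. The spectral theorem and dominated convergence give, as $t\to0$,
\begin{align*}
u_e&=1+t\xi_e+o(t)&&\text{in }L^2(\cM),\\
u_e&=1+t\xi_e+t^2(\tfrac12\xi_e^2+\zeta_e)+o(t^2)&&\text{in }L^1(\cM).
\end{align*}
Write $u_j,\xi_j,\zeta_j,c_j$ for the values on the side $e_j$ of $P$. We have $\sum_j\xi_j=0$, and
\[
u_1\cdots u_N-1=\sum_j(u_j-1)+\sum_{i<j}(u_i-1)\,u_{i+1}\cdots u_{j-1}\,(u_j-1).
\]
It follows that, in $L^1(\cM)$,
\begin{equation}\label{second}
\frac{u_1\cdots u_N-1}{t^2}\,\longrightarrow\, Q+\sum_j\zeta_j,\qquad Q=\frac12\sum_{i<j}[\xi_i,\xi_j].
\end{equation}

We claim that $\zeta$ can be chosen to make this limit arbitrarily small. By the Hahn--Banach theorem, it suffices to show that $\tau(sQ)=0$ whenever $s\in\cM$ is skew-adjoint and annihilates all the sums $\sum_j\zeta_j$.

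Let $\gamma P$ be the tile adjacent to $P$ along one of its sides. Put a skew-adjoint element $a$ on that side, and let $\zeta$ be the sum of all $\Gamma$-translates of this cochain. Then
\[
\sum_j\zeta_j\,=\,a-\sgn(\gamma)\,\pi(\gamma)^{-1}a\,\pi(\gamma).
\]
Hence $\pi(\gamma)s\pi(\gamma)^{-1}=\sgn(\gamma)s$. These $\gamma$ generate $\Gamma$, so $s\in\cC$. Now \eqref{XX} gives
\[
\tau(s\,\xi_i\xi_j)\,=\,-\langle c_i,c_j\rangle\bigl(\tau(ps)\tau(q)+\tau(p)\tau(qs)\bigr).
\]
This is symmetric in $i$ and $j$, because $\varphi$ is real. So $\tau(sQ)=0$, as claimed.

For each $k$, therefore, there are a positive $t\le1/k$ and an edge function $u$ for $\pi$ with
\[
\|u_e-1-t\xi_e\|_2<t/k\ \text{ for all }e,\qquad\|\pi^u(w)-1\|_1<t^2/k .
\]
The function $u$ lifts to edge functions for the $\sigma_\nu$. To see this, take one edge $e$ in each $\hG$-orbit, lift a bounded logarithm of $u_e$, average it over the stabilizer of $e$, and exponentiate. For these edges fix sequences representing $\xi_e$, independent of $k$. Then the corresponding inequalities for matrices hold for almost all $\nu$. Let $k$ grow slowly.
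\end{proof}

\subsection{Irreducibility of the deformation}

\begin{lem}\label{gap}
Let $y_\nu$ be a norm bounded sequence of Hermitian matrices, representing an element $y$ with $\tau(y)=0$. Suppose that
\[
\|[\sigma_\nu^{u_\nu}(\gamma),y_\nu]\|_2=o(t_\nu)\qquad\text{for every }\gamma\in\hG^+ .
\]
Then $y=0$.
\end{lem}

\begin{proof}
Since $u_{\nu,e}\to1$, we have $y\in\cC$. We first show that $y$ commutes with every $\xi_e$.

Put $f^0_\nu(v)=u_\nu(v,v_0)\,y_\nu\,u_\nu(v_0,v)$. The hypothesis says that for each vertex $v$ and each $\gamma\in\hG^+$,
\[
\|f^0_\nu(\gamma v)-\sigma_\nu(\gamma)f^0_\nu(v)\sigma_\nu(\gamma)^{-1}\|_2=o(t_\nu).
\]
Average over the stabilizers of representative vertices and extend equivariantly. We get $f_\nu\in C^0_\nu$ with $\|f_\nu(v)-f^0_\nu(v)\|_2=o(t_\nu)$ for each $v$. Moreover
\[
f^0_\nu(e_+)-f^0_\nu(e_-)\,=\,u_{\nu,e}^{-1}\,[f^0_\nu(e_-),\,u_{\nu,e}-1].
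\]
So $Z_\nu=df_\nu/t_\nu$ satisfies $Z_\nu(e)\to[y,\xi_e]$ for each edge $e$. As $\xi$ is coclosed, $\|d^*Z_\nu\|\to0$. By Lemma \ref{low}(3), for a representative edge $e$ the element $[y,\xi_e]$ lies in every $W(\lambda)$.

On the other hand, $[y,\xi_e]$ is an $L^2$-limit of linear combinations of elements $aGb$ and their adjoints, with $a,b\in\mathcal A$. By \eqref{G2} and Lemma \ref{low}(1), $P_{1/j}[y,\xi_e]\to0$ as $j\to\infty$. Therefore $[y,\xi_e]=0$. By equivariance this holds for all $e$.

Now let $s=s^*\in\cC$ commute with all the $\xi_e$, and put $s_1=psp$ and $s_2=qsq$. Then $s_1X_e-X_es_2=p[s,\xi_e]q=0$. Choose $e$ with $c_e\ne0$. By \eqref{XX},
\[
\tau(s_1^2)\,\tau(q)+\tau(p)\,\tau(s_2^2)-2\,\tau(s_1)\,\tau(s_2)\,=\,0 .
\]
The left hand side is $\|s_1\otimes q-p\otimes s_2\|_2^2$. So $s_1=\mu p$ and $s_2=\mu q$ for a single scalar $\mu$.

Take $s=y$. Since $\tau(y)=0$, we get $pyp=qyq=0$. Next take $s=y^2$, and put $b=pyq$. We get $bb^*=\mu p$ and $b^*b=\mu q$. These have the same trace, and $\tau(p)\ne\tau(q)$. So $\mu=0$, and $y=0$.
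\end{proof}

\begin{proof}[Proof of Proposition \ref{red}]
The representations $\sigma_\nu^{u_\nu}$ are admissible, and they represent $\pi$. Apply Proposition \ref{graph} to them. By Lemma \ref{deform}, we obtain $\sigma'_\nu$, $x_\nu$ and $y_\nu$ for which all four errors are $o(t_\nu)$. By Lemma \ref{gap}, $y_\nu\to0$. So $(x_\nu)$ represents a unitary, which conjugates $\pi$ to the homomorphism represented by the $\sigma'_\nu$.
\end{proof}

\section{The stability theorem}\label{sec6}

\begin{proof}[Proof of Theorem \ref{main}]
We run the following argument first for $\Gamma^+$ and then for $\Gamma$, so that Corollary \ref{irred} is available both times.

Let $\rho:\Gamma\to U(\cM)$ be a homomorphism. Choose a maximal family of orthogonal nonzero projections $r_1,r_2,\dots$ commuting with $\rho$, such that for each $j$ one of the following holds:
\begin{itemize}
\item $\rho r_j$ generates a matrix algebra;
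\item the commutant of $\rho r_j$ in $r_j\cM r_j$ consists of the scalars.
\end{itemize}
In the first case $\rho r_j$ is liftable: it is conjugate to the homomorphism given by copies of one finite dimensional representation, plus a bounded number of trivial summands. In the second case it is liftable by Corollary \ref{irred}.

Put $r_0=1-\sum_{j\ge1}r_j$, and suppose that $r_0\neq0$. By maximality, the algebra generated by $\rho r_0$ has no finite dimensional summand, and its commutant in $r_0\cM r_0$ has no minimal projection. So this commutant contains nonzero projections $q$ of arbitrarily small trace.

The group $\Gamma$ is residually finite. Regular representations of its finite quotients therefore give a homomorphism $z:\Gamma\to U(q\cM q)$ with $\tau(z(\gamma))=0$ for all $\gamma\ne1$. It generates the group von Neumann algebra of $\Gamma$, which has no finite dimensional summand. So Proposition \ref{red} applies, in $r_0\cM r_0$, to
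\[
\pi\,=\,\rho\,(r_0-q)\oplus z .
\]
Thus $\pi$ is liftable. As $\tau(q)\to0$ these homomorphisms tend to $\rho r_0$, which is therefore liftable too.

All of this holds for any choice of matrix lifts of the $r_j$. So the direct sum of $\rho r_0,\dots,\rho r_k$ and the trivial representation on the remaining corner is liftable. As $k\to\infty$ these sums tend to $\rho$.
\end{proof}

The theorem identifies the limit of the moduli spaces in large rank. Let $\mathcal X_n$ be the set of normalized characters of representations $\Gamma\to U(n)$. For a cocompact Fuchsian group, it is the union of the moduli spaces of semistable parabolic bundles of rank $n$ and parabolic degree zero, with weights in $|Z_i|^{-1}\bbz$. Let $\mathcal X_\infty$ be the set of \emph{hyperlinear characters}, that is, of functions $\tau\circ\rho$ where $\rho$ is a homomorphism to some $U(\cM)$. We use the topology of pointwise convergence on $\Gamma$.

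\begin{cor}
Every hyperlinear character of $\Gamma$ is a limit of normalized characters of finite dimensional unitary representations. The sets $\mathcal X_n$ converge to $\mathcal X_\infty$ in the Hausdorff sense.
\end{cor}

\begin{proof}
The first statement follows from liftability. It shows that $\mathcal X_\infty$ is the closure of $\bigcup_n\mathcal X_n$, which is compact. Each point of $\mathcal X_m$ is a limit of points of $\mathcal X_n$ as $n\to\infty$: take $\lfloor n/m\rfloor$ copies and add trivial summands. The second statement follows by compactness.
\end{proof}

\section{Examples}\label{sec7}

\subsection{The genus zero, three point case}
Let $\Gamma$ be the triangle group with orders $m_1,m_2,m_3$. Take
\[
C_1=\mathrm{diag}(e^{2\pi\sqrt{-1}/m_1},1,\dots,1),\qquad C_2=C_3=1 .
\]
Then $\|C_1C_2C_3-1\|_2\le2/\sqrt n$. The determinant shows that no solution of $C_1C_2C_3=1$ has these conjugacy classes. So the change of multiplicities in Proposition \ref{adm} cannot be avoided.

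\subsection{Removing one dimension}
Take any representation $\Gamma\to U(n+1)$, and delete the last row and column of each generator. The resulting matrices are within $O(n^{-1/2})$ of unitary matrices which satisfy the relations up to $O(n^{-1/2})$. By Theorem \ref{main} they are within $o(1)$ of a representation of dimension $n$. This holds even when the original representation is rigid. For groups with property (T), the same construction is the source of instability in \cite{BL}.

\subsection{Almost representations with a spectral gap}
In one case the proof is effective. Let $\Gamma=\Gamma^+$, and let $\sigma$ be admissible. Suppose that for some $0<\lambda\le1$ and all traceless $a$ we have
\[
\sum_\gamma\|[\sigma(\gamma),a]\|_2^2\,\ge\,\lambda\|a\|_2^2 ,
\]
where the sum is over the generators. Put $\kappa=\|\sigma(w)-1\|_1$. In Proposition \ref{graph} we then have $\|y\|_2\le C(\kappa/\lambda)^{1/2}$, so $x$ is within $C(\kappa/\lambda)^{1/2}$ of a unitary matrix. Hence $\sigma$ is within $C(\kappa/\lambda)^{1/2}$ of a representation of $\Gamma$ with the same rank and type.

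\end{document}
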